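\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Osh}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gbar}{\overline{G}}

\begin{document}

\title{\bf Smooth compactifications of $\PGL(d)^n/\PGL(d)$ \\ over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Each pair of factors defines a rational map from a compactification of
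$\PGL(d)^n/\PGL(d)$ to the space of complete collineations. We determine which
sets of these maps can be made regular on a compactification that is smooth
over $\Z$. This is possible for all $d$ exactly when the pairs form a graph
without a $K_4$-minor. In particular, for $n \geq 4$ and large $d$, Lafforgue's
compactification has no resolution that is smooth over $\Z$, equivariant or
not. The obstruction comes from the fundamental group of a link.
\end{abstract}

\section{Introduction}

Let $G = \PGL(d)$, regarded as a group scheme over $\Z$, and let $G^n/G$ be the
quotient by the diagonal subgroup acting on the right. For $n=2$ this is a copy
of $G$. Its classical compactification is the space $\Gbar$ of {\em complete
collineations} \cite{Th}, the closure of the image of
\begin{equation}\label{eqn:cc}
G \,\longrightarrow\, \prod_{s=1}^{d-1} \PP\bigl({\rm End}(\wedge^s \Z^d)\bigr).
\end{equation}
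It is smooth over $\Z$, and its boundary has normal crossings. For larger $n$
one looks for a compactification with the same properties on which the
{\em ratios}
$$ \pi_{ij} \colon G^n/G \rightarrow \Gbar, \qquad
(g_1,\ldots,g_n) \mapsto g_i g_j^{-1}, $$
remain regular.

Lafforgue \cite{Laf} constructed compactifications $\Omega_{d,n}$ over $\Z$ to
which all ratios extend. His assertion that they are toroidal is correct for
$n \leq 3$, but it was withdrawn in general in the erratum to \cite{Laf}. He
later showed, by means of Mn\"ev's theorem, that constructions of this kind
produce arbitrary singularities as $n$ grows \cite{Chir}. Faltings \cite{Fal}
studied the same spaces in order to resolve matrix equations that arise from
Shimura varieties. Cartwright and Sturmfels \cite{CS} found another
compactification, inside the Hilbert scheme of the diagonal in $(\PP^{d-1})^n$.
It too is singular. These results concern particular compactifications. We ask
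when {\em any} smooth one exists.

Fix a connected graph $\Gamma$ on $\{1,\ldots,n\}$. A {\em smooth model} for
$(\Gamma,d)$ over a ring $R$ is a smooth proper $R$-scheme $X$ that contains
$(G^n/G)_R$ as an open subscheme, such that $\pi_{ij}$ extends to $X$ for every
edge $ij$ of $\Gamma$. It is a {\em normal crossings model} if, in addition, $X$
is projective, the action of $G^n$ extends to $X$, and the boundary is a
divisor with normal crossings relative to $R$.

\begin{thm}\label{thm:main}
The following are equivalent for a connected graph $\Gamma$.
\begin{enumerate}
\item[(a)] The complete graph $K_4$ is not a minor of $\Gamma$.
\item[(b)] For every $d$, there is a normal crossings model for $(\Gamma,d)$
over $\Z$.
\item[(c)] There is a finitely generated domain $R$ of characteristic zero such
that, for every $d$, there is a smooth model for $(\Gamma,d)$ over $R$.
\end{enumerate}
\end{thm}

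Condition (c) involves neither the group action nor the boundary. For a single
value of $d$, Hironaka's theorem gives a model over some $\Z[1/N]$. The issue is
thus whether the construction can be made independent of the characteristic.

In Section 2 we prove that (a) implies (b), by gluing copies of $\Omega_{d,3}$.
For a cycle, this resolves the matrix equation $A_1 \cdots A_n = t \cdot {\rm Id}$.

Section 3 contains the main construction. We encode any local system on a
polyhedron in $\R^3$ by four filtrations of a vector space. A torus link then
yields four filtrations in characteristic $p$ that cannot be lifted modulo
$p^2$ with their six pairwise relative positions preserved. The ingredients are
the Scarf complex \cite{BPS}, Klyachko's description of toric vector bundles
\cite{Kly}, and monads \cite{BH}. Related pathologies were found by Billey and
Vakil \cite{BV}, who prescribe all multiple intersections of the flags, and by
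Payne \cite{Pay}, who uses many filtrations. The idea of starting from a
representation that does not lift goes back to Serre \cite{Ser}.

In Section 4 we turn these filtrations into an arc that does not lift. We
conclude that a graph with a $K_4$-minor has no smooth model over $\Z/p^2$, for
any odd prime $p$ and all large $d$. Our method does not decide whether smooth
models exist over the field $\mathbb{F}_p$ itself, and we do not treat $p=2$.

\section{Gluing triangles}

This section is devoted to the existence statement.

\begin{thm}\label{thm:exists}
If $\Gamma$ has no $K_4$-minor then $(\Gamma,d)$ has a normal crossings model
over $\Z$ for every $d$.
\end{thm}

We pass through a larger class of spaces. A {\em logarithmic model} is a
projective $\Z$-scheme $X$ with a fine and saturated log structure, log smooth
over $\Z$, whose locus of trivial log structure is $G^n/G$, and to which the
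$G^n$-action and the ratios along the edges of $\Gamma$ extend. Such an $X$ is
log regular, so its log structure consists of the functions that are invertible
on $G^n/G$; see \cite{Kato2, Niz}. Hence the action and the ratios are
morphisms of log schemes, where $\Gbar$ carries the log structure of its
boundary.

Our building block is the case of three factors of Lafforgue's theorem, which
is not affected by the erratum.

\begin{thm}[{Lafforgue \cite{Laf}, \cite[Chapter 3]{Chir}}]\label{thm:laf}
The scheme $\Omega_{d,3}$ is a projective $G^3$-equivariant compactification of
$G^3/G$ over $\Z$ to which the three ratios extend. It has a smooth morphism to
the quotient stack of a normal toric scheme by its torus, and $G^3/G$ is the
preimage of the open orbit.
\end{thm}

Thus $\Omega_{d,3}$ is a logarithmic model for the triangle.

\begin{lem}\label{lem:logsmooth}
If $X$ is a logarithmic model and $ij$ is an edge of $\Gamma$, then
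$\pi_{ij}\colon X \rightarrow \Gbar$ is log smooth.
\end{lem}

\begin{proof}
The Lie algebra of $G \times G$ generates the logarithmic tangent bundle of
$\Gbar$. This can be checked on geometric fibers. There, $\Gbar$ has an open
subset $U^- \times \A^{d-1} \times U^+$, where $U^\pm$ are the unitriangular
subgroups. Every orbit meets $\A^{d-1}$, the boundary is cut out by the
coordinates on $\A^{d-1}$, and the diagonal torus $\Gm^{d-1}$ of $G$ scales
these coordinates in the standard way \cite[\S 6.1]{BK}. So the Lie algebras of
$U^-$, of the torus, and of $U^+$ span the logarithmic tangent space at each
point of $\A^{d-1}$.

Let $\mathfrak{g}$ be the Lie algebra of $G$. Since $\pi_{ij}$ is equivariant,
it follows that the composition
$$ \pi_{ij}^*\, \Omega^1_{\Gbar/\Z}(\log) \,\longrightarrow\,
\Omega^1_{X/\Z}(\log) \,\longrightarrow\, \Osh_X \otimes (\mathfrak{g}^n)^* $$
is locally split injective. Hence so is the first map. As $X$ is log smooth
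over $\Z$, this implies that $\pi_{ij}$ is log smooth
\cite[Proposition 3.12]{Kato1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exists}]
The cases $n \leq 2$ are classical. A model for a graph is also a model for its
connected spanning subgraphs, so we may assume that $\Gamma$ is edge-maximal
without a $K_4$-minor. Such a graph is obtained from triangles by repeatedly
pasting two graphs along an edge \cite[Proposition 7.3.1]{Die}.

Suppose that $\Gamma$ is the union of $\Gamma_1$ and $\Gamma_2$, which meet in
an edge $ij$, and that these have logarithmic models $X_1$ and $X_2$. Let $X$
be the fiber product of $X_1$ and $X_2$ over $\Gbar$, formed with the two maps
$\pi_{ij}$ in the category of fine and saturated log schemes. It is finite over
the ordinary fiber product, and hence projective. By Lemma \ref{lem:logsmooth}
it is log smooth over $X_1$, and hence over $\Z$. Its trivial locus is the fiber
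product of the trivial loci over $G$, which is $G^n/G$. The group $G^n$ acts by
functoriality, and each ratio along an edge factors through $X_1$ or $X_2$. By
induction and Theorem \ref{thm:laf}, the graph $\Gamma$ has a logarithmic model
$X$.

Every noetherian log regular scheme has a log blow-up that is regular
\cite[Theorem 5.10]{Niz}. Let $X' \rightarrow X$ be such a blow-up. It is
projective, log \'etale, and an isomorphism over $G^n/G$. The characteristic
monoids of $X'$ are free. Being log smooth over $\Z$, the scheme $X'$ is
therefore smooth over $\Z$, with relative normal crossings boundary.

It remains to extend the action. The center of the blow-up is a coherent ideal
in the characteristic sheaf of $X$. Pull it back to $G^n \times X$ by the action
and by the projection. Along each fiber $G^n \times \{x\}$, the two pullbacks
are locally constant subsheaves of a constant sheaf, and they agree at the
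identity. These fibers are connected. So the center is invariant, and $G^n$
acts on $X'$.
\end{proof}

\begin{example}
Let $\Gamma$ be a cycle, and let $X$ be a normal crossings model. Each ratio
$\pi_{i,i+1}$ maps $X$ to the projective space of $d \times d$-matrices. Let $Y$
be the total space of the direct sum of the $n$ tautological line bundles,
pulled back to $X$. Then $Y$ is smooth over $\Z$, and it maps projectively and
birationally onto the closure, in the space of all $n$-tuples of matrices, of
$$ \bigl\{ (A_1,\ldots,A_n) \in \GL(d)^n \,:\,
A_1 A_2 \cdots A_n = t \cdot {\rm Id} \hbox{ for some scalar } t \bigr\}. $$
The function $t$ is regular on $Y$. It is invertible away from the boundary of
$X$ and the $n$ coordinate hyperplane bundles, so it is locally a monomial
times a unit. Hence the hypersurface $t=p$ in $Y$ is regular, and its reduced
fiber over $p$ has normal crossings. These cyclic equations are among the
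matrix singularities studied in \cite{Fal}. \qed
\end{example}

\section{Four flags and a local system}

From now on, $k$ is a perfect field of characteristic $p>0$, and
$\Lambda = W_2(k)$ is its ring of Witt vectors of length two. For
$k = \mathbb{F}_p$ this is $\Z/p^2$.

A {\em filtration} of a free module $V$ over $k$ or $\Lambda$ is a decreasing
sequence $(F^m)_{m \in \Z}$ of direct summands, equal to $V$ for $m \ll 0$ and
to $0$ for $m \gg 0$. Two filtrations are {\em compatible} if $V$ has a basis
such that every member of either filtration is spanned by basis vectors. Over a
field this always holds. Over $\Lambda$ it says that the relative position of
the two filtrations is constant. By a {\em lift} of an object over $k$ we mean
a flat object over $\Lambda$ with the given reduction.

\begin{thm}\label{thm:flags}
Let $L$ be a local system of finite-dimensional $k$-vector spaces on a compact
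connected polyhedron $P \subset \R^3$. For every sufficiently large $d$ there
are four filtrations of $k^d$ with the following property: if they lift to
pairwise compatible filtrations of $\Lambda^d$, then $L$ lifts to $\Lambda$.
\end{thm}

The proof needs two lemmas. The first one replaces $P$ by a complex whose face
poset sits inside $\Z^4$. We order $\R^4$ coordinatewise. The {\em label}
$a_\sigma$ of a nonempty finite set $\sigma \subset \R^4$ is its coordinatewise
maximum.

\begin{lem}\label{lem:scarf}
There is a finite simplicial complex $K$ with vertices in $\Z^4$ such that:
\begin{enumerate}
\item[(1)] faces $\tau,\sigma$ of $K$ satisfy $a_\tau \leq a_\sigma$ only if
$\tau \subseteq \sigma$;
\item[(2)] no vertex is strictly smaller than the label of a face in all four
coordinates;
\item[(3)] there are continuous maps $P \rightarrow K \rightarrow P$ whose
composition is homotopic to the identity.
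\end{enumerate}
\end{lem}

\begin{proof}
Identify $\R^3$ with the hyperplane $H \subset \R^4$ of vectors with coordinate
sum zero, and use the maximum norm. Choose a neighborhood $W$ of $P$ in $H$ that
retracts onto $P$. Choose $\epsilon>0$ such that $W$ contains all points of $H$
within distance $10\epsilon$ of $P$. Triangulate $P$ by simplices of diameter at
most $\epsilon$. Near each vertex $v$ pick a rational point $v' \in H$, at
distance at most $\epsilon$, in such a way that no two of these points agree in
any coordinate. Let $S$ be the set of all $v'$. It is an antichain.

The {\em Scarf complex} $\Delta$ consists of the nonempty subsets of $S$ whose
label is not the label of any other subset. It is a simplicial complex with
vertex set $S$; see \cite{BPS}. If $\sigma \in \Delta$ and a point $z \in S$
satisfies $z \leq a_\sigma$, then $\sigma \cup \{z\}$ has the same label as
$\sigma$, so $z \in \sigma$. If the inequality were strict in all coordinates,
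then $\sigma \setminus \{z\}$ would have that label too. So (1) and (2) hold for
every subcomplex of $\Delta$.

For $c \in \R^4$, put $S_c = \{z \in S : z \leq c\}$, and let $\Delta_c$ be the
subcomplex of $\Delta$ induced on $S_c$. We recall why $\Delta_c$ is
contractible when $S_c$ is not empty. If $b$ is a label, let $\sigma_b$ be the
set of points of $S$ that share a coordinate with $b$. The subsets with label
$b$ are exactly those lying between $\sigma_b$ and $S_b$. Start with the full
simplex on $S_c$. Go through the labels $b \leq c$ with $\sigma_b \neq S_b$,
larger ones first, and remove all faces with label $b$. A face that contains
$\sigma_b$ is not in $\Delta$, and its label is at least $b$. If it is still
present when we reach $b$, then its label equals $b$. So $\sigma_b$ is a free
face of $S_b$, and each removal is a collapse. What remains is $\Delta_c$.

For a simplex $\rho$ of $P$, let $c(\rho)$ be the label of
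$\{v' : v \hbox{ a vertex of } \rho\}$. Define $K$ to be the union of the
complexes $\Delta_{c(\rho)}$. These are contractible and increase with $\rho$.
Working skeleton by skeleton, we get a map $f \colon P \rightarrow K$ with
$f(\rho) \subseteq \Delta_{c(\rho)}$. Let $g\colon K \rightarrow H$ be the map
that fixes the vertices and is affine on each face.

If $v$ is a vertex of $\rho$, and $z \in H$ satisfies $z \leq c(\rho)$, then the
coordinates of $z-v'$ are at most $3\epsilon$ and sum to zero. So they are at
least $-9\epsilon$. Hence both $\rho$ and $g(\Delta_{c(\rho)})$ lie in the ball
of radius $10\epsilon$ around $v$. It follows that $g$ maps $K$ into $W$, and
that the straight line homotopy from $g \circ f$ to the inclusion stays in $W$.
Composing $g$ with the retraction gives (3). Finally, we rescale $S$ to make it
integral.
\end{proof}

Let $U = \A^4 \setminus \{0\}$, with coordinates $x_1,\ldots,x_4$. By a
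{\em bundle} we mean a $\Gm^4$-equivariant vector bundle on $U$, over $k$ or
over $\Lambda$. Let $E$ be a bundle over $k$, and let $V$ be its space of
invariant sections on the open orbit. Following Klyachko \cite{Kly}, we define
four filtrations of $V$ by
$$ F_i^m \,=\, \bigl\{ v \in V \,:\, x_i^{-m} v
\hbox{ is regular at the generic point of } \{x_i=0\} \bigr\}. $$

\begin{lem}\label{lem:rees}
If $F_1,\ldots,F_4$ lift to pairwise compatible filtrations, then $E$ lifts to
a bundle over $\Lambda$.
\end{lem}

\begin{proof}
Let $U_{ij} \subset U$ be the affine open set on which the two coordinates other
than $x_i$ and $x_j$ are invertible. A rational section of $E$ is regular if it
is regular in codimension one, so
\begin{equation}\label{eqn:rees}
H^0(U_{ij},E) \,\,=\,\, \bigoplus_{a \in \Z^4}
\bigl(F_i^{a_i} \cap F_j^{a_j}\bigr)\, x^{-a}.
\end{equation}
Insert the lifted filtrations into the right hand side. A basis adapted to both
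of them shows that the result is a free module over $\Lambda[U_{ij}]$ whose
reduction is (\ref{eqn:rees}). Inverting $x_j$ removes the dependence on the
$j$-th filtration. So these modules glue to an equivariant lift $\mathcal{E}$ of
the restriction $E'$ of $E$ to $U' = \bigcup U_{ij}$.

The complement of $U'$ in $U$ has codimension three. If $\iota$ is the
inclusion of $U'$, then $\iota_* E' = E$ and $R^1\iota_* E' = 0$, because $E$ is
locally free on a smooth variety. Therefore the sequence
$0 \rightarrow E' \stackrel{p}{\rightarrow} \mathcal{E} \rightarrow E'
\rightarrow 0$ stays exact when we apply $\iota_*$. This says that
$\iota_*\mathcal{E}$ is flat over $\Lambda$ with reduction $E$. It is the
desired bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flags}]
We may assume $L \neq 0$. Take $K$ as in Lemma \ref{lem:scarf} and pull $L$ back
to $K$. By (3) it suffices to lift this pullback, which we again call $L$. We
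may then replace $K$ by its $2$-skeleton. The local system is given by vector
spaces $L_\sigma$ and compatible isomorphisms $L_\tau \rightarrow L_\sigma$ for
faces $\tau \subseteq \sigma$.

All $\Hom$ and $\Ext$ groups below are equivariant. For $a \in \Z^4$ let
$\Osh(a)$ be the trivial line bundle twisted by a character, normalized so that
$\Ext^i(\Osh(a),\Osh(b))$ is the part of $H^i(U,\Osh)$ in degree $b-a$. Thus:
\begin{itemize}
\item $\Hom(\Osh(a),\Osh(b))$ is spanned by $x^{b-a}$ if $a \leq b$, and is zero
otherwise;
\item $\Ext^1$ and $\Ext^2$ between these line bundles are zero;
\item $\Ext^3(\Osh(a),\Osh(b))$ is zero unless $b_i < a_i$ for all $i$.
\end{itemize}
Let $A$, $B_0$ and $C$ be the direct sums of $L_\sigma \otimes \Osh(a_\sigma)$
over the vertices, edges and triangles of $K$, respectively. Multiplying the
entries of the cochain complex of $L$ by the monomials $x^{a_\sigma - a_\tau}$,
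we obtain a complex
\begin{equation}\label{eqn:cochain}
A \stackrel{\delta}{\longrightarrow} B_0 \stackrel{\delta}{\longrightarrow} C.
\end{equation}
Property (2) of $K$ says that $\Ext^3(C,A)=0$.

We enlarge (\ref{eqn:cochain}) to a monad. Fix an integer $N$ greater than all
differences between coordinates of vertices of $K$, and set
$$ B_+ = \bigoplus_{i=1}^4 A \otimes \Osh(Ne_i), \qquad
B_- = \bigoplus_{i=1}^4 C \otimes \Osh(-Ne_i), \qquad
B = B_0 \oplus B_+ \oplus B_- . $$
Let $\alpha \colon A \rightarrow B$ have the components $\delta$,
$(x_1^N,\ldots,x_4^N)$ and $0$. Let $\beta\colon B \rightarrow C$ have the
components $\delta$, $0$ and $(x_1^N,\ldots,x_4^N)$. Then $\beta\alpha=0$, and at
every point of $U$ the map $\alpha$ is injective and $\beta$ is surjective.
Hence $Q = {\rm coker}(\alpha)$ and $E = \ker(\beta)/{\rm im}(\alpha)$ are
bundles, and we have exact sequences
\begin{equation}\label{eqn:display}
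0 \rightarrow E \rightarrow Q \rightarrow C \rightarrow 0
\qquad \hbox{and} \qquad
0 \rightarrow A \rightarrow B \rightarrow Q \rightarrow 0 .
\end{equation}
Our choice of $N$ guarantees, over $k$ as well as over $\Lambda$, that
\begin{equation}\label{eqn:far}
\Hom(A,B_-) \,=\, 0 \qquad \hbox{and} \qquad \Hom(B_+,C) \,=\, 0 .
\end{equation}
We can raise the rank of $E$ to any larger value $d$ by repeating one of the
line bundles in $B_+$, with zero components in $\alpha$ and $\beta$. This does
not affect (\ref{eqn:far}). We claim that the four filtrations of $E$ have the
stated property.

Suppose they lift to pairwise compatible filtrations. By Lemma \ref{lem:rees},
$E$ lifts. For bundles $\mathcal{M}$ and $\mathcal{M}'$ over $\Lambda$ with
reductions $M$ and $M'$, there is an exact sequence
\begin{equation}\label{eqn:bockstein}
\Ext^i(\mathcal{M},\mathcal{M}') \,\longrightarrow\, \Ext^i(M,M')
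\,\longrightarrow\, \Ext^{i+1}(M,M').
\end{equation}
We lift $A$, $B$ and $C$ as sums of line bundles, and apply
(\ref{eqn:bockstein}) three times.

First, $\Ext^2(C,B)$ and $\Ext^3(C,A)$ vanish, so $\Ext^2(C,Q)=0$. Since
$\Ext^1(C,C)=0$, also $\Ext^2(C,E)=0$. So the first extension in
(\ref{eqn:display}) lifts, and its middle term is a lift of $Q$. Second,
$\Ext^1(A,A)$ and $\Ext^2(B,A)$ vanish, so $\Ext^2(Q,A)=0$. So the second
extension lifts, with this lift of $Q$ on the right. Third, $\Ext^1(B,B)=0$. So
the identity of $B$ lifts to an isomorphism between the middle term and our
chosen lift of $B$.

We have found lifts of $\alpha$ and $\beta$ whose composition is zero. By
(\ref{eqn:far}), the summands $B_+$ and $B_-$ contribute nothing to that
composition. Hence the complex (\ref{eqn:cochain}) lifts. By property (1), the
only nonzero blocks of the lifted differentials belong to pairs of incident
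faces. After removing the monomial and the incidence sign, such a block is a
lift of $L_\tau \rightarrow L_\sigma$, and so it is an isomorphism. A vertex of
a triangle lies on exactly two of its edges, and the equation $\delta\delta=0$
says that the two resulting compositions agree. These isomorphisms therefore
form a local system over $\Lambda$ that lifts $L$.
\end{proof}

It remains to find a local system in three-space that does not lift.

\begin{prop}\label{prop:link}
If $p$ is odd, then some compact connected polyhedron $P \subset \R^3$ carries
a local system of rank $p+1$ over $k$ that does not lift to $\Lambda$.
\end{prop}

\begin{proof}
Put $q=p^2$. In a solid torus $S^1 \times D^2 \subset \R^3$, with both factors
viewed inside $\mathbb{C}$, consider the set
$$ (S^1 \times S^1) \,\cup\,
\bigl\{ (z^q, s z) \,:\, z \in S^1,\ 0 \leq s \leq 1 \bigr\}, $$
and let $P$ be a polyhedral copy of it. This is a torus, to which the mapping
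cylinder of a $q$-fold covering of the circle is attached along a simple
nonseparating curve. By van Kampen's theorem,
$$ \pi_1(P) \,=\, \langle\, x,y \,:\, x^q y = y x^q \,\rangle . $$
This is the group of the $(2,2q)$ torus link.

Let $J$ be the nilpotent Jordan block of size $p+1$, with integer entries. Over
$k$, send $x$ to $1+J$, and send $y$ to any invertible matrix that does not
commute with $J^p$. As $(1+J)^q=1$ over $k$, this is a representation.

A lift of the first matrix has the form $1+J+pM$. Its $q$-th power is
$$ (1+J)^q \,+\, p \sum_{i=0}^{q-1} (1+J)^i M (1+J)^{q-1-i}. $$
In characteristic $p$ we have $\sum_i \xi^i \eta^{q-1-i} = (\xi-\eta)^{q-1}$. So
the sum reduces to $({\rm ad}\, J)^{q-1}(M)$. This is zero, because $J^{p+1}=0$
and $q-1 \geq 2p+1$. Modulo $p^2$, the binomial coefficient $\binom{q}{i}$ is
$0$ for $0<i<p$, and it is $p$ for $i=p$. Hence the $q$-th power of every lift
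equals $1+pJ^p$. This matrix commutes with no lift of the image of $y$.
\end{proof}

\begin{remark}
With three filtrations, Lemma \ref{lem:scarf} would apply only to polyhedra in
the plane. Their fundamental groups are free, so all their local systems lift.
This matches the special role of triangles in Section~2. \qed
\end{remark}

\section{An arc that does not lift}

We can now prove the nonexistence statement.

\begin{thm}\label{thm:none}
Suppose that $\Gamma$ has a $K_4$-minor and that $p$ is odd. For all
sufficiently large $d$, there is no smooth model for $(\Gamma,d)$ over
$\Lambda = W_2(k)$.
\end{thm}

For $a \in \Z^d$ we write $t^a$ for the diagonal matrix with entries $t^{a_r}$.
An invertible matrix $h$ defines the filtration
$$ F(a,h)^m \,=\, h^{-1} \cdot {\rm span}\{ e_r : a_r \geq m \}, $$
and every filtration has this form. The next lemma relates compatibility to
complete collineations.

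\begin{lem}\label{lem:smith}
Let $a,b \in \Z^d$ and $h,h' \in \GL(d,\Lambda)$. Suppose that the morphism
$t \mapsto t^a\, h h'^{-1}\, t^{-b}$ from $\mathbb{G}_{m,\Lambda}$ to $G$ extends
to a morphism $\A^1_\Lambda \rightarrow \Gbar$. Then $F(a,h)$ and $F(b,h')$ are
compatible.
\end{lem}

\begin{proof}
Put $M = t^a h h'^{-1} t^{-b}$. Its $s \times s$-minors are monomials
$c_\mu t^{m_\mu}$. Let $I_s(M)$ be the $\Lambda[t]$-module that they generate.
We claim that $I_s(M)$ is generated by a power of $t$. This is clear for $s=d$.
For $s<d$, project to the $s$-th factor in (\ref{eqn:cc}). Line bundles on
$\A^1_\Lambda$ are trivial, so the extended map is given by polynomials $f_\mu$
that generate the unit ideal and differ from the minors by a common unit of
$\Lambda[t,t^{-1}]$. Choose $\nu$ such that $f_\nu(0)$ is a unit. Then $c_\nu$
is a unit, and
$$ c_\mu t^{m_\mu} f_\nu \,=\, c_\nu t^{m_\nu} f_\mu . $$
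Comparing coefficients of $t^{m_\mu}$ shows that $c_\mu=0$ whenever
$m_\mu<m_\nu$. This proves the claim.

In particular, some entry of $M$, say in position $(r,l)$, is a unit times
$t^m$ and generates $I_1(M)$. Use it to clear the rest of its row and column.
We only need to add row $r$ to rows $r'$ with $a_{r'} \geq a_r$, and column $l$
to columns $l'$ with $b_{l'} \leq b_l$. These operations are invertible over
$\Lambda[t]$, so they preserve each $I_s(M)$. They amount to changing $h$ and
$h'$ without changing $F(a,h)$ and $F(b,h')$.

The entries of the remaining block $M'$ are divisible by $t^m$, and hence
$I_s(M) = t^m I_{s-1}(M')$. So we can repeat the procedure with $M'$. In the
end, $hh'^{-1}$ has one nonzero entry in each row and column. The columns of
$h^{-1}$ then form a basis adapted to both filtrations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:none}]
By Theorem \ref{thm:flags} and Proposition \ref{prop:link}, for large $d$ there
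are filtrations $F_1,\ldots,F_4$ of $k^d$ that have no pairwise compatible
lifts. Choose four disjoint connected subgraphs $\Gamma_1,\ldots,\Gamma_4$ of
$\Gamma$, any two of which are joined by an edge. Assign $F_l$ to every vertex
of $\Gamma_l$, and assign $F_1$ to all other vertices. Write the filtration at
the vertex $i$ as $F(a^{(i)},h_i)$. These data define an arc
$$ \gamma \colon \mathbb{G}_{m,k} \rightarrow G^n/G, \qquad
t \,\mapsto\, \bigl(t^{a^{(1)}} h_1, \ldots, t^{a^{(n)}} h_n\bigr). $$

Since $\Gamma$ is connected, the ratios along its edges embed $(G^n/G)_\Lambda$
into a product of copies of $\Gbar_\Lambda$. Let $Z$ be the scheme-theoretic
closure of the image. It contains $(G^n/G)_\Lambda$ as an open subscheme. We
let $\Gm$ act on $Z$ through the cocharacter $(t^{a^{(1)}},\ldots,t^{a^{(n)}})$
of $G^n$. The arc extends to an equivariant morphism
$\overline{\gamma} \colon \A^1_k \rightarrow Z$.

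Suppose that $X$ is a smooth model over $\Lambda$. As $X$ is proper, $\gamma$
extends to a morphism $\A^1_k \rightarrow X$. As $X$ is smooth and $\A^1$ is
affine, this lifts to a morphism $\A^1_\Lambda \rightarrow X$. Compose it with
the extended ratios. The schematically dense open set $\mathbb{G}_{m,\Lambda}$
is mapped into $G^n/G$, so we obtain a morphism $\A^1_\Lambda \rightarrow Z$
that lifts $\overline{\gamma}$.

We next make this lift equivariant. The action of $\Gm$ is diagonal in the
coordinates (\ref{eqn:cc}), so $\overline{\gamma}(0)$ has an invariant affine
neighborhood ${\rm Spec}(D)$ in $Z$. This neighborhood contains the whole arc.
The ring $D$ is $\Z$-graded, and our lift is a homomorphism
$\phi \colon D \rightarrow \Lambda[t]$ that is graded modulo $p$. For $f \in D$
of degree $m$, let $\phi_0(f)$ be the term of degree $m$ in $\phi(f)$. All other
terms of $\phi(f)$ are divisible by $p$, and the product of two such terms is
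zero. It follows that $\phi_0(ff') = \phi_0(f)\phi_0(f')$ for homogeneous $f$
and $f'$. So $\phi_0$ is a graded homomorphism of $\Lambda$-algebras, and it
defines an equivariant lift $\widetilde{\gamma}\colon \A^1_\Lambda \rightarrow Z$
of $\overline{\gamma}$.

The point $\widetilde{\gamma}(1)$ lies in $G^n/G$. The map
$\GL(d)^n \rightarrow G^n/G$ is smooth, so this point is represented by matrices
$\widetilde{h}_i$ that lift the $h_i$. By equivariance, $\widetilde{\gamma}(t)$
is represented by the matrices $t^{a^{(i)}} \widetilde{h}_i$. Lemma
\ref{lem:smith} shows that the filtrations $F(a^{(i)},\widetilde{h}_i)$ and
$F(a^{(j)},\widetilde{h}_j)$ are compatible for every edge $ij$.

Two compatible filtrations with the same reduction are equal. Hence all
vertices of $\Gamma_l$ carry the same lift of $F_l$. The edges between the
subgraphs $\Gamma_l$ show that these four lifts are pairwise compatible. This
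contradicts the choice of $F_1,\ldots,F_4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:exists} says that (a) implies (b), and (b) clearly implies
(c). Let $R$ be as in (c). After inverting one element, we may assume that $R$
is smooth over $\Z[1/2]$. Let $k$ be the residue field at a maximal ideal. It
is a finite field of odd characteristic. By smoothness, $R \rightarrow k$ lifts
to a homomorphism $R \rightarrow W_2(k)$. Base change gives smooth models over
$W_2(k)$ for all $d$. By Theorem \ref{thm:none}, $\Gamma$ has no $K_4$-minor.
\end{proof}

We close by returning to Lafforgue's spaces. By a {\em resolution over $\Z$} of
a compactification of $G^n/G$ we mean a proper morphism from a smooth
$\Z$-scheme that is an isomorphism over $G^n/G$.

\begin{cor}
The compactifications $\Omega_{d,n}$ have resolutions over $\Z$ for all $d$ if
and only if $n \leq 3$.
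\end{cor}

\begin{proof}
For $n \leq 3$ we use the log blow-up from Section 2. For $n \geq 4$, a
resolution would be a smooth model for the complete graph $K_n$, and Theorem
\ref{thm:none} rules this out for large $d$.
\end{proof}

\begin{remark}
The dimension $d$ in our construction depends on a fine triangulation of $P$,
and it is surely far from optimal. We do not know the smallest $d$ for which
$(K_4,d)$ has no smooth model over $\Z$. \qed
\end{remark}

\end{document}
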